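\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[The Bergman projection for Reinhardt domains]{The $L^p$ boundedness of the Bergman projection for bounded pseudoconvex Reinhardt domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a bounded pseudoconvex Reinhardt domain in $\C^n$ we attach a width $W$ and, when $W<\infty$, a positive integer $\kappa$. If $W=\infty$, the Bergman projection is bounded on $L^p$ only for $p=2$. If $W<\infty$ and $\kappa\ge\min\{3,n-1\}$, it is bounded exactly for $p\in(\frac{2\kappa}{\kappa+1},\frac{2\kappa}{\kappa-1})$, and the number $3$ cannot be lowered. This settles the problem in $\C^2$. It also gives a smoothly bounded pseudoconvex domain whose Bergman projection is bounded only on $L^2$.
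\end{abstract}

\maketitle

\section{Introduction}

A singular boundary can restrict the set of $p$ for which the Bergman projection is bounded on $L^p$. In \cite{C}, Chen finds the range $(\frac{2n}{n+1},\frac{2n}{n-1})$ for a class of Hartogs domains in $\C^n$, modeled on
\begin{equation}\label{model}
\Big\{\max_{1\le j\le l}|\tilde z_j|<|z_{k+1}|<\dots<|z_n|<1\Big\},
\end{equation}
where $\tilde z_1,\dots,\tilde z_l$ are blocks of the variables $z_1,\dots,z_k$. In \cite{EM}, Edholm and McNeal treat the triangles $|z_1|^\gamma<|z_2|<1$, and show that the range depends on the arithmetic of $\gamma$. Further families appear in \cite{H,FD}. The most general result of this kind known to us is due to Bender, Chakrabarti, Edholm and Mainkar \cite{BCEM}. For a bounded domain in $\C^n$ defined by exactly $n$ monomial inequalities with rational exponents, they obtain the range $(\frac{2\kappa}{\kappa+1},\frac{2\kappa}{\kappa-1})$, where $\kappa$ is an integer that they call the complexity. Endpoint estimates are studied in \cite{HW,CH}.

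The range can also collapse to $p=2$. Zeytuncu \cite{Z1} gives non-smooth complete Reinhardt domains with this property, and his survey \cite{Z2} asks whether the range of a smoothly bounded pseudoconvex domain always contains an interval around $2$. For radial weights on the disk, Li and Wang \cite{LW} have recently shown that the range is either $\{2\}$ or $(1,\infty)$.

The several-variable results above concern special families, for which one has an explicit kernel or a covering by a product domain. In this paper $\Omega$ is an \emph{arbitrary} bounded pseudoconvex Reinhardt domain in $\C^n$, $n\ge2$, and $P$ is its Bergman projection. We say that $P$ is bounded on $L^p$ if $\|Pf\|_p\le A\|f\|_p$ for all $f\in L^p\cap L^2$. The logarithmic image
\[
K=\{y\in\R^n:(e^{-y_1},\dots,e^{-y_n})\in\Omega\}
\]
is open and convex. Its recession cone $\cR=\{v:K+v\subset K\}$ lies in $[0,\infty)^n$. Put
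\[
\Lambda=\{\xi\in\R^n:\xi\cdot v>0\text{ for all }v\in\cR\setminus\{0\}\},\qquad \Lambda_\Z=\Lambda\cap\Z^n .
\]
For $\xi\in\Lambda$ we define a height function, a bounded \emph{cap}, and a norm by
\begin{gather*}
\ell_\xi(y)=\xi\cdot y-\inf_{x\in K}\xi\cdot x,\qquad Q_\xi=\{y\in K:\ell_\xi(y)<1\},\\
\|\eta\|_\xi=\sup_{y,y'\in Q_\xi}\eta\cdot(y-y').
\end{gather*}
With $\one=(1,\dots,1)$, the \emph{width} of $\Omega$ is
\[
W=\sup_{\beta\in\Lambda_\Z}\|\one\|_\beta .
\]
Thus $W<\infty$ means that $|z_1\cdots z_n|$ varies by a uniformly bounded factor on each of the sets $\{z\in\Omega:|z^\beta|>e^{-1}\sup_\Omega|z^\beta|\}$, $\beta\in\Lambda_\Z$.

We call $\cR$ \emph{rational} if it is generated by finitely many integer vectors. In that case, extending the definition in \cite{BCEM}, we set
\[
\kappa=\max\{u_1+\dots+u_n: u\text{ is a primitive integer vector on an extreme ray of }\cR\},
\]
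with $\kappa=1$ if $\cR=\{0\}$. Finally, we say that $\Omega$ is of \emph{ridge type} if
\begin{equation}\label{ridge}
K=\{f_1<0,\dots,f_m<0\},\qquad f_j(y)=\sum_{k=1}^M\varphi_{jk}(a_k\cdot y),
\end{equation}
with $a_k\in\R^n\setminus\{0\}$ and convex functions $\varphi_{jk}:\R\to\R$. This covers every domain given by finitely many inequalities $\sum_kc_k|z^{a_k}|<1$ with $c_k>0$ and real exponents. Our main result is the following.

\begin{theorem}\label{main}
Let $1<p<\infty$.
\begin{enumerate}
\item If $W=\infty$, then $P$ is bounded on $L^p$ only for $p=2$.
\item If $W<\infty$, then $\cR$ is rational, and $P$ can be bounded on $L^p$ only if
\begin{equation}\label{range}
\frac{2\kappa}{\kappa+1}<p<\frac{2\kappa}{\kappa-1}.
\end{equation}
\item Suppose that $W<\infty$, and that either $\kappa\ge\min\{3,n-1\}$ or $\Omega$ is of ridge type. Then $P$ is bounded on $L^p$ if and only if \eqref{range} holds.
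\end{enumerate}
\end{theorem}

For $n=2$ the condition on $\kappa$ is void, so the theorem gives the range of every bounded pseudoconvex Reinhardt domain in $\C^2$. Part (3) comes from the next statement, which also shows that some hypothesis is needed there.

\begin{theorem}\label{bdd}
Suppose that $W<\infty$ and that \eqref{range} holds. Then $P$ is bounded on $L^p$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\frac32\le p\le3$;
\item[(b)] $\frac{2n-2}{n}<p<\frac{2n-2}{n-2}$;
\item[(c)] $\Omega$ is of ridge type.
\end{enumerate}
On the other hand, if $n\ge3$, every rational cone in $[0,\infty)^n$ is the cone $\cR$ of some $\Omega$ with $W<\infty$ for which $P$ is unbounded on $L^p$ for all $p\ge\frac{3n-2}{n-2}$.
\end{theorem}

\begin{remark}
By (a), in every dimension $P$ is bounded for some $p\ne2$ if and only if $W<\infty$. By the last assertion, \eqref{range} is not always sufficient when $\kappa=1$, $n\ge3$, or when $\kappa=2$, $n\ge7$. Since $\frac{3n-2}{n-2}\to3$, the interval in (a) is the largest one that works in all dimensions.
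\end{remark}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $K$ be a polyhedron, that is, let $\Omega$ be defined by any finite number of monomial inequalities with real exponents. The range is \eqref{range} if $\cR$ is rational, and $\{2\}$ otherwise.
\item If $\Omega$ is convex, then $P$ is bounded on $L^p$ for $1<p<\infty$ when $n=2$, for $\frac43<p<4$ when $n=3$, and for $\frac32\le p\le3$ for all $n$.
\item There is a bounded pseudoconvex complete Reinhardt domain in $\C^2$ with $C^\infty$ boundary for which $P$ is bounded on $L^p$ only for $p=2$.
\item For $\{z\in\C^3:|z_1|<1,\ |z_2|<1,\ |z_1|^2|z_2|^4+|z_3|^2<1\}$, the range is also $\{2\}$.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (1) contains the theorem of \cite{BCEM}, and part (3) answers the question from \cite{Z2} in the negative. The domains \eqref{model} have $W<\infty$ and $\kappa=n$ (see Section 6), so Theorem \ref{main} contains their range from \cite{C}.
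\end{remark}

Our proof uses no formula for the kernel. Necessity comes from testing on monomials, as in \cite{D,Z1,LW}. For sufficiency we cut the frequencies into boxes dual to the caps. This scheme, with its almost orthogonality step, was developed for symmetric cones by B\'ekoll\'e, Bonami, Garrig\'os, Peloso and Ricci (see \cite{BBGR}). Related decompositions of general convex sets are used for Paley--Wiener spaces by Bampouras and Perfekt \cite{BP}. The scheme needs a bound for the overlap of the caps, which on a symmetric cone comes from the group structure. We prove such bounds for all convex sets in Section 3.

\section{Transfer to a periodic tube}

\subsection{Logarithmic coordinates}
Throughout, $\frac1p+\frac1q=1$ and $t=1-\frac2p$, so that \eqref{range} reads $|t|<1/\kappa$. Since $P$ is self-adjoint, it is bounded on $L^p$ if and only if it is bounded on $L^q$. Let $\T^n=(\R/2\pi\Z)^n$ carry normalized measure, and put
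\[
I(\xi)=\int_Ke^{-\xi\cdot y}\,dy .
\]
This is finite exactly when $\xi\in\Lambda$. Square integrable holomorphic functions extend across the coordinate hyperplanes, so the monomials $z^{\beta-\one}$, $\beta\in\Lambda_\Z$, form an orthogonal basis of the Bergman space.

Write $z_j=e^{-y_j+i\theta_j}$. The map $f\mapsto G(y,\theta)=e^{t\one\cdot y}z_1\cdots z_nf(z)$ is a constant multiple of an isometry from $L^p(\Omega)$ onto $L^p(K\times\T^n)$. It turns $P$ into the operator $T_t$ whose Fourier coefficients in $\theta$ are
\begin{equation}\label{T}
\widehat{T_tG}(y,\beta)=\frac{e^{-(\beta-t\one)\cdot y}}{I(2\beta)}\int_Ke^{-(\beta+t\one)\cdot y'}\,\widehat G(y',\beta)\,dy'
\end{equation}
for $\beta\in\Lambda_\Z$, and $0$ for the other $\beta\in\Z^n$.

\subsection{The caps}
For $\xi\in\Lambda$, choose $y_\xi\in\overline K$ with $\ell_\xi(y_\xi)=0$. Let $V(\xi)=|Q_\xi|$ and $B_\xi(a)=\{\xi+\eta:\|\eta\|_\xi\le a\}$. We write $\lesssim$ and $\sim$ for inequalities with constants independent of the points and frequencies involved.

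\begin{lemma}\label{caps}
Let $\xi\in\Lambda$.
\begin{enumerate}
\item For $\lambda\ge1$ we have $Q_\xi\subset Q_{\xi/\lambda}\subset y_\xi+\lambda(Q_\xi-y_\xi)$. Hence $V(\xi/\lambda)\le\lambda^nV(\xi)$, $\|\cdot\|_{\xi/\lambda}\le\lambda\|\cdot\|_\xi$, and $\int_Ke^{-c\ell_\xi}\sim V(\xi)$ for fixed $c>0$. Also
\begin{equation}\label{growth}
|\eta\cdot(y-y_\xi)|\le\|\eta\|_\xi\,(1+\ell_\xi(y)),\qquad y\in K.
\end{equation}
\item $|B_\xi(a)|\sim a^n/V(\xi)$.
\item If $\xi'\in B_\xi(\frac14)$, then $\xi'\in\Lambda$, the functions $1+\ell_\xi$ and $1+\ell_{\xi'}$ agree on $\overline K$ within a factor $2$, the norms $\|\cdot\|_\xi$ and $\|\cdot\|_{\xi'}$ agree within a factor $4$, and $V(\xi')\sim V(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\in K$, $\lambda\ge1$ and $\ell_\xi(y)<\lambda$, then $y_\xi+(y-y_\xi)/\lambda\in Q_\xi$ by convexity. This gives (1); for \eqref{growth} take $\lambda=1+\ell_\xi(y)$. The set $B_\xi(1)-\xi$ is the polar of $Q_\xi-Q_\xi$, so (2) follows from John's theorem.

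For (3), \eqref{growth} gives
\begin{equation}\label{pert}
\tfrac34\ell_\xi(y)-\tfrac14\le\xi'\cdot(y-y_\xi)\le\tfrac54\ell_\xi(y)+\tfrac14 .
\end{equation}
So $\xi'\in\Lambda$, and the infimum over $K$ of the middle term lies in $[-\frac14,0]$. Therefore $\frac34(1+\ell_\xi)\le1+\ell_{\xi'}\le\frac32(1+\ell_\xi)$. In particular $Q_\xi\subset Q_{\xi'/4}$ and $Q_{\xi'}\subset Q_{\xi/4}$, and (1) applies.
\end{proof}

\section{Estimates for the caps}

For measurable $a\ge0$ on $\Lambda$, let
\[
\cA a(y)=\int_\Lambda a(\xi)\,\chi_{Q_\xi}(y)\,V(\xi)\,d\xi .
\]
We say that $K$ satisfies $(S_r)$ if
\[
\int_K(\cA a)^r\,dy\lesssim\int_\Lambda a^r\,V^2\,d\xi\qquad\text{for all }a\ge0.
\]
By Fubini's theorem, $(S_1)$ always holds.

\subsection{The $L^2$ estimate}
The next argument is a relative of the Fej\'er--Riesz proof of Hilbert's inequality.

\begin{lemma}\label{L2}
Every $K$ satisfies $(S_r)$ for $1\le r\le2$.
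\end{lemma}

\begin{proof}
By interpolation it suffices to take $r=2$. Put $b=aV$; we may assume that $b$ is bounded, with compact support in $\Lambda$. Let $h(\xi)=\inf_{x\in K}\xi\cdot x$. Define $F$ on $\R^{n+1}$ by $F(\tau,\xi)=b(\xi)$ if $\xi\in\Lambda$ and $1<\tau+h(\xi)<2$, and $F=0$ otherwise. Then $\|F\|_2=\|b\|_2$. For $y\in K$ consider the entire function
\[
H_y(\zeta)=\iint F(\tau,\xi)\,e^{-\zeta(\tau+\xi\cdot y)}\,d\tau\,d\xi .
\]
Where $F\neq0$, the number $\tau+\xi\cdot y=\tau+h(\xi)+\ell_\xi(y)$ is positive, and it is less than $3$ if $y\in Q_\xi$. So $H_y$ is bounded on $\operatorname{Re}\zeta\ge0$, and $H_y(1)\ge e^{-3}\cA a(y)$. Moreover $H_y(i\sigma)=\widehat F(\sigma,\sigma y)$.

Let $d\mu=d\sigma/(\pi(1+\sigma^2))$ be harmonic measure at $\zeta=1$, and note that $\int\log|\sigma|\,d\mu=0$. Subharmonicity of $\log|H_y|$ and Jensen's inequality give
\[
H_y(1)^2\le\exp\int_\R\log\big(|H_y(i\sigma)|^2|\sigma|^n\big)\,d\mu\le\frac1\pi\int_\R|\widehat F(\sigma,\sigma y)|^2|\sigma|^n\,d\sigma .
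\]
The Jacobian of $(\sigma,y)\mapsto(\sigma,\sigma y)$ is $|\sigma|^n$. Integrating over $y\in K$ and using Plancherel's theorem, we get $\|\cA a\|_2^2\lesssim\|F\|_2^2=\int a^2V^2d\xi$.
\end{proof}

\subsection{Counting caps}
Let $D_\xi=Q_\xi-Q_\xi$. For $y\in K$ and $R\ge2$ put
\[
Z(y,R)=\{\xi\in\Lambda:y\in Q_\xi,\ y+R^{-1}D_\xi\subset K\},\qquad N(R)=\sup_{y\in K}\int_{Z(y,R)}V\,d\xi .
\]
Let $E_y=(K-y)\cap(y-K)$ be the Macbeath region at $y$, translated to the origin. It is a bounded symmetric convex open set, and $D_\xi\subset RE_y$ for $\xi\in Z(y,R)$.

\begin{lemma}\label{count}
If $N(R)\lesssim R^\gamma$, then $(S_r)$ holds for all $r\ge1$ with $\gamma(r-1)<1$.
\end{lemma}

\begin{proof}
If $x$ is the centroid of $Q_\xi$, then $D_\xi\subset(n+1)(Q_\xi-x)$. So for $R>n+1$, every $y\in x+(1-\frac{n+1}R)(Q_\xi-x)$ satisfies $y+R^{-1}D_\xi\subset Q_\xi$. Hence
\[
|\{y\in Q_\xi:\xi\notin Z(y,R)\}|\lesssim V(\xi)/R .
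\]
Write $\cA=\sum_{k\ge1}\cA_k$, where $\cA_k$ integrates over the $\xi$ for which $k$ is the least positive integer with $\xi\in Z(y,2^k)$. The norm of $\cA_k$ from $L^1(V^2d\xi)$ to $L^1(K)$ is $\lesssim2^{-k}$, and its norm from $L^\infty$ to $L^\infty$ is at most $N(2^k)$. So its $L^r$ norm is $\lesssim2^{-k(1-\gamma(r-1))/r}$, which is summable.
\end{proof}

The exponent below is familiar from the counting of Macbeath regions (see \cite{AFM}). We give a direct proof, based on Minty's change of variables.

\begin{lemma}\label{general}
For every $K$ we have $N(R)\lesssim R^{(n-2)/2}\log^2R$. Hence $(S_r)$ holds for $1\le r<\frac n{n-2}$.
\end{lemma}

\begin{proof}
Let $d=n-1$, let $L\subset[-1,1]^d$ be convex, and let $0<\varepsilon\le\frac12$. We first show that
\begin{equation}\label{minty}
\big|\{(x,\eta)\in L\times\R^d:|\eta|\le1,\ \eta\cdot x\le\inf_{x'\in L}\eta\cdot x'+\varepsilon\}\big|\lesssim\varepsilon^{(d+1)/2}\log(1/\varepsilon).
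\end{equation}
Consider the part where $\frac12<|\eta|\le1$, for any $\varepsilon>0$. Use the variables $x$ and $u=x-\eta$, and note that $u$ is bounded. If $(x,\eta)$ and $(\tilde x,\tilde\eta)$ are two points of this part with the same $u$, then
\[
-\varepsilon\le\tilde\eta\cdot(x-\tilde x)=\eta\cdot(x-\tilde x)-|x-\tilde x|^2\le\varepsilon-|x-\tilde x|^2 .
\]
So for fixed $u$, the point $x$ lies in a ball of radius $\sqrt{2\varepsilon}$ and in a slab of width $4\varepsilon$. This part therefore has measure $\lesssim\varepsilon^{(d+1)/2}$. By scaling, the part where $2^{-i-1}<|\eta|\le2^{-i}$ has measure $\lesssim2^{-id}(2^i\varepsilon)^{(d+1)/2}\le\varepsilon^{(d+1)/2}$. The part where $|\eta|\le\varepsilon$ has measure $\lesssim\varepsilon^d\le\varepsilon^{(d+1)/2}$. This proves \eqref{minty}.

Now fix $y$. The integral $\int_{Z(y,R)}V\,d\xi$ is the measure of
\[
\Sigma=\{(x,\xi):\xi\in Z(y,R),\ x\in Q_\xi\}.
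\]
It is unchanged by affine maps of $K$, acting dually on $\xi$. By John's theorem we may assume that $y=0$ and that $E_y$ lies between the balls of radii $1$ and $\sqrt n$. On $\Sigma$ we then have $|\xi|\le\ell_\xi(0)<1$, $|x|\le\sqrt nR$ and $|\xi\cdot x|<1$.

The part of $\Sigma$ where $|x|_\infty\le1$ has bounded measure. Let $\lambda\ge1$ be a power of $2$, and consider the part where $\lambda<|x_1|=|x|_\infty\le2\lambda$; the other coordinates are treated alike. Write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$. Given $x$ and $\xi'$, the number $\xi_1$ lies in an interval of length $2/\lambda$. Given $x_1$, the point $x'$ minimizes $\xi'\cdot x'$, up to an error $1$, on the slice $\{x'\in[-2\lambda,2\lambda]^d:(x_1,x')\in K\}$. Rescale the slice and apply \eqref{minty} with $\varepsilon=1/(2\lambda)$. The measure of this part is
\[
\lesssim\lambda\cdot\lambda^{-1}\cdot\lambda^d\cdot\lambda^{-(d+1)/2}\log(2\lambda)=\lambda^{(n-2)/2}\log(2\lambda).
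\]
Sum over $\lambda\le\sqrt nR$, and apply Lemma \ref{count}.
\end{proof}

\begin{lemma}\label{ridgelem}
If $K$ has the form \eqref{ridge}, then $N(R)\lesssim(\log R)^{2M+m}$. Hence $(S_r)$ holds for $1\le r<\infty$.
\end{lemma}

\begin{proof}
Let $\xi\in\Lambda$ and $s_k=a_k\cdot y_\xi$. By the Kuhn--Tucker theorem \cite[\S\S23, 28]{R}, there are $\lambda_j\ge0$ and subgradients $g_{jk}$ of $\varphi_{jk}$ at $s_k$ such that $\lambda_jf_j(y_\xi)=0$ and $\xi=-\sum_{j,k}\lambda_jg_{jk}a_k$. Consequently
\begin{equation}\label{KT}
\ell_\xi(x)=\sum_{k=1}^M\psi_k(a_k\cdot x)+\sum_{j=1}^m\lambda_j|f_j(x)|,\qquad x\in K,
\end{equation}
where $\psi_k(s)=\sum_j\lambda_j[\varphi_{jk}(s)-\varphi_{jk}(s_k)-g_{jk}(s-s_k)]\ge0$.

Fix $y$, and let $\xi\in Z(y,R)$. For $w\in E_y$ we have $\ell_\xi(y+w)+\ell_\xi(y-w)<2$, and both terms are nonnegative. With Lemma \ref{caps}(1), this gives
\[
y+E_y\subset Q_{\xi/2}\subset y+2RE_y .
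\]
Attach to $\xi$ the $2M+m$ numbers
\[
u_k^\pm(\xi)=\sup_{x\in Q_{\xi/2}}\pm a_k\cdot(x-y),\qquad v_j(\xi)=\sup_{x\in Q_{\xi/2}}|f_j(x)|.
\]
Then $u_k^\pm(\xi)/\sup_{w\in E_y}a_k\cdot w\in[1,2R]$. The function $|f_j|$ is positive and concave on $K$, and $y-(x-y)/(2R)\in K$ for $x\in Q_{\xi/2}$. Hence $v_j(\xi)/|f_j(y)|\in[1,2R+1]$. So $Z(y,R)$ splits into $\lesssim(\log R)^{2M+m}$ classes, in each of which all these numbers vary by a factor of at most $2$.

Let $\xi,\xi'$ be in the same class, let $x\in Q_{\xi'}$, and put $\bar x=(x+y)/2\in Q_{\xi'}$. Then $a_k\cdot\bar x$ lies in the closure of the interval $a_k\cdot Q_{\xi/2}$, and $|f_j(\bar x)|\le2v_j(\xi)$. Each term of \eqref{KT} is at most $2$ on $Q_{\xi/2}$. Therefore $\ell_\xi(\bar x)\le2M+4m$, and
\[
\ell_\xi(x)\le2\ell_\xi(\bar x)\le A:=4M+8m .
\]
This gives $V(\xi')\lesssim V(\xi)$. Exchanging $\xi$ and $\xi'$ gives $\|\xi'\|_\xi\le A$. By Lemma \ref{caps}(2), the integral of $V$ over each class is $\lesssim1$. Now apply Lemma \ref{count}.
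\end{proof}

\section{The monomial test}

\begin{lemma}\label{test}
If $P$ is bounded on $L^p$ for some $p>2$, then $W<\infty$, and $\beta-t\one\in\Lambda$ for all $\beta\in\Lambda_\Z$.
\end{lemma}

\begin{proof}
Apply \eqref{T} to $g(y)e^{i\beta\cdot\theta}$ with $g\in C_c(K)$, and take the supremum over $g$. We get
\begin{equation}\label{mon}
\|e^{-(\beta-t\one)\cdot y}\|_{L^p(K)}\,\|e^{-(\beta+t\one)\cdot y}\|_{L^q(K)}\lesssim I(2\beta).
\end{equation}
In particular $\beta-t\one\in\Lambda$. Let $h=\inf_K\beta\cdot y$ and $w=\|\one\|_\beta$. Shrink $Q_\beta$ by the factor $\frac14$ toward a point of $\overline{Q_\beta}$ where $\one\cdot y$ is largest, and also toward one where it is smallest. We obtain two subsets of $Q_\beta$, each of measure $4^{-n}V(\beta)$, and $\one\cdot y$ on the first exceeds $\one\cdot y$ on the second by at least $w/2$. Restricting the two norms to these sets, we see that the left side of \eqref{mon} is $\gtrsim e^{-2h}e^{tw/2}V(\beta)$. The right side is $\lesssim e^{-2h}V(\beta)$ by Lemma \ref{caps}(1). So $w$ is bounded independently of $\beta$.
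\end{proof}

When $\cR\ne\{0\}$, let $S=\{v\in\cR:\one\cdot v=1\}$ and $g(\xi)=\min_{v\in S}\xi\cdot v$. Then $\Lambda=\{g>0\}$ and $g(\xi+s\one)=g(\xi)+s$. If $\cR$ is rational, then
\begin{equation}\label{gap}
\min_{\beta\in\Lambda_\Z}g(\beta)=1/\kappa .
\end{equation}
Indeed, $\beta\cdot u\ge1$ for each primitive extreme generator $u$, which gives $g(\beta)\ge1/\kappa$. For equality take $u$ with $\one\cdot u=\kappa$. Choose $\gamma,\xi\in\Z^n$ with $\gamma\cdot u=1$, $\xi\cdot u=0$, and $\xi\cdot u'>0$ for the other extreme generators $u'$. Then $\beta=\gamma+N\xi$ works for large $N$.

\begin{lemma}\label{rational}
If $W<\infty$, then $\cR$ is rational.
\end{lemma}

\begin{proof}
Assume $\cR\neq\{0\}$, and put $\delta=1/(4W)$. By Lemma \ref{caps}(3), $\beta-\delta\one\in\Lambda$ for all $\beta\in\Lambda_\Z$. So $g$ omits $(0,\delta]$ on $\Z^n$. Adding integer multiples of $\one$, we see that it omits $(0,\delta]+\Z$.

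Let $v$ be an exposed point of $S$, that is, the unique minimizer on $S$ of some functional $\xi$. Choose $\beta_N\in\Z^n$ with $|\beta_N-N\xi|\le\sqrt n$. For fixed $\gamma\in\Z^n$, the minimizers of $\beta_N$ and of $\beta_N+\gamma$ on $S$ tend to $v$. Hence $g(\beta_N+\gamma)-g(\beta_N)\to\gamma\cdot v$. Along a subsequence, $g(\beta_N)$ converges modulo $1$ to some $a$. Then $a+\gamma\cdot v\notin(0,\delta)+\Z$ for all $\gamma\in\Z^n$. The group $\{\gamma\cdot v:\gamma\in\Z^n\}$ contains $1$, so it equals $\frac1m\Z$ for an integer $m\le1/\delta$. Thus $mv$ is a nonnegative integer vector whose entries sum to $m$, and there are only finitely many such $v$. By Straszewicz's theorem \cite[\S18]{R}, $S$ is their convex hull.
\end{proof}

Finiteness of $W$ controls small shifts of $\beta$ in the direction $\one$. The next lemma extends this control to all shifts allowed by \eqref{gap}.

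\begin{lemma}\label{shift}
Let $W<\infty$ and $0\le t<1/\kappa$. There is $c>0$ such that
\[
(\beta\pm t\one)\cdot(y-y_\beta)\ge c\,(1+\ell_\beta(y))-c^{-1}\qquad(\beta\in\Lambda_\Z,\ y\in K).
\]
\end{lemma}

\begin{proof}
Fix an integer $J>\max\{4W,(1/\kappa-t)^{-1}\}$, and let $|s|\le t$. By Dirichlet's theorem there are integers $a$ and $1\le m\le J$ with $|ms-a|\le1/J$. Put $\gamma=m\beta+a\one$. Then $\gamma\in\Lambda_\Z$. This is trivial if $\cR=\{0\}$, and otherwise $g(\gamma)\ge m(1/\kappa-t)-1/J>0$ by \eqref{gap}. Since $W/J<\frac14$, we have $m(\beta+s\one)\in B_\gamma(\frac14)$. Lemma \ref{caps} now gives $\beta+s\one\in\Lambda$ and
\[
\|\one\|_{\beta+s\one}\le m\|\one\|_{m(\beta+s\one)}\le4JW .
\]
So we can go from $\beta$ to $\beta\pm t\one$ in at most $16JW+1$ steps, to each of which Lemma \ref{caps}(3) applies. With $c=2^{-16JW-1}$ we get
\[
c(1+\ell_\beta)\le1+\ell_{\beta\pm t\one}\le c^{-1}(1+\ell_\beta)\quad\text{on }\overline K .
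\]
Finally, $(\beta\pm t\one)\cdot(y-y_\beta)=\ell_{\beta\pm t\one}(y)-\ell_{\beta\pm t\one}(y_\beta)$.
\end{proof}

\section{Proof of Theorem \ref{bdd}}

\subsection{Boundedness}
By duality we may assume $p\ge2$, so that $0\le t<1/\kappa$. In cases (a), (b) and (c), the property $(S_{p-1})$ holds by Lemmas \ref{L2}, \ref{general} and \ref{ridgelem} respectively. We show that it implies the boundedness of $T_t$. Constants may now depend on $\Omega$ and $p$.

\emph{Step 1: frequency boxes.} With $c$ from Lemma \ref{shift}, put $\sigma=\min\{c/2,1/4\}$ and $\rho=\sigma/(68n)$. Choose a maximal family $\beta_j\in\Lambda_\Z$ for which the sets $B_{\beta_j}(\rho)$ are disjoint. We abbreviate the subscript $\beta_j$ to $j$, and write $V_j=V(\beta_j)$.

For each $\beta\in\Lambda_\Z$, the set $B_\beta(\rho)$ meets some $B_j(\rho)$, and then $\beta\in B_j(17\rho)$ by Lemma \ref{caps}(3). If $B_i(\sigma)$ meets $B_j(\sigma)$, then the two norms agree within a factor $16$, $V_i\sim V_j$, and $B_i(\rho)\subset B_j(9)$. Comparing volumes, we see that each $B_j(\sigma)$ meets a bounded number of the others.

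Call a smooth function $m$ \emph{$j$-adapted with constant $A$} if it is supported in $B_j(\sigma)$ and
\[
|\partial_{\eta_1}\cdots\partial_{\eta_k}m|\le A\|\eta_1\|_j\cdots\|\eta_k\|_j\qquad(0\le k\le n+1)
\]
for all directions $\eta_i$. A linear change of variables makes $\|\cdot\|_j$ comparable to the Euclidean norm, and shows that the Fourier transform of $m$ has $L^1$ norm $\lesssim A$. So the multiplier $m(D):e^{i\beta\cdot\theta}\mapsto m(\beta)e^{i\beta\cdot\theta}$ is an integral of translations. It has norm $\lesssim A$ on $L^s(\T^n)$ for $1\le s\le\infty$.

Using John ellipsoids, choose real functions $\varphi_j,\psi_j$, $j$-adapted with uniform constants, such that $\varphi_j=1$ on $B_j(17\rho)$ and $\psi_j=1$ on the support of $\varphi_j$. The functions $\omega_j=\varphi_j\prod_{i<j}(1-\varphi_i)$ are also uniformly adapted. Their supports lie in $\Lambda$, and $\sum_j\omega_j=1$ on $\Lambda_\Z$. With $s_*=\min\{s,\frac s{s-1}\}$, we have
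\begin{equation}\label{orth}
\Big\|\sum_j\psi_j(D)u_j\Big\|_{L^s(\T^n)}\lesssim\Big(\sum_j\|u_j\|_{L^s(\T^n)}^{s_*}\Big)^{1/s_*}.
\end{equation}
For $s=1,\infty$ this is the triangle inequality. For $s=2$ it follows from Plancherel's theorem and bounded overlap. The other cases follow by interpolation.

\emph{Step 2: a discrete form of $(S_r)$.} If $(S_r)$ holds, then for fixed $\varepsilon>0$ and all $d_j\ge0$,
\begin{equation}\label{disc}
\int_K\Big(\sum_jd_je^{-\varepsilon\ell_j}\Big)^rdy\lesssim\sum_jd_j^rV_j .
\end{equation}
To see this, let $\lambda\ge1$, and let $a$ equal $d_j$ on $(4\lambda)^{-1}B_j(\rho)$ and $0$ elsewhere. These sets are disjoint and have measure $\sim\lambda^{-n}/V_j$. For $\xi$ in the $j$-th set, Lemma \ref{caps} gives $Q_{\beta_j/\lambda}\subset Q_\xi$ and $V_j\lesssim V(\xi)\lesssim\lambda^nV_j$. Hence
\[
\sum_jd_j\chi_{Q_{\beta_j/\lambda}}\lesssim\lambda^n\cA a,\qquad\int a^rV^2d\xi\lesssim\lambda^n\sum_jd_j^rV_j .
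\]
So the $L^r$ norm of the first sum is $\lesssim\lambda^{2n}(\sum d_j^rV_j)^{1/r}$. Since $e^{-\varepsilon\ell_j}\le\sum_{\lambda=1}^\infty e^{-\varepsilon(\lambda-1)}\chi_{Q_{\beta_j/\lambda}}$ on $K$, we obtain \eqref{disc}.

\emph{Step 3: factorization.} Define
\[
a_j^\pm(y,\xi)=\psi_j(\xi)e^{-(\xi\pm t\one)\cdot(y-y_j)},\qquad b_j(\xi)=\frac{\omega_j(\xi)V_j}{\int_Ke^{-2\xi\cdot(x-y_j)}dx}.
\]
For $\xi\in B_j(\sigma)$, Lemma \ref{shift} and \eqref{growth} give
\[
(\xi\pm t\one)\cdot(y-y_j)\ge\tfrac c2(1+\ell_j(y))-c^{-1}.
\]
Differentiating the exponential in the direction $\eta$ produces a factor of size at most $\|\eta\|_j(1+\ell_j(y))$. So $a_j^\pm(y,\cdot)$ is $j$-adapted with constant $\lesssim e^{-c\ell_j(y)/4}$. Similarly, by \eqref{pert} and Lemma \ref{caps}(1), the denominator of $b_j$ is $\sim V_j$ on $B_j(\sigma)$, and its derivatives are $\lesssim V_j\prod\|\eta_i\|_j$ there. So $b_j$ is $j$-adapted with a uniform constant.

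For a finite sequence $u=(u_j)$ of functions on $\T^n$, put
\[
U^\pm u(y,\cdot)=\sum_j\psi_j(D)\,a_j^\pm(y,D)\,u_j .
\]
Let $s\in\{p,q\}$ and $r=s/s_*$, so that $r=p-1$ or $r=1$. By \eqref{orth} and \eqref{disc},
\begin{equation}\label{synth}
\|U^\pm u\|_{L^s(K\times\T^n)}^s\lesssim\int_K\Big(\sum_je^{-c\ell_j(y)/4}\|u_j\|_s^{s_*}\Big)^rdy\lesssim\sum_jV_j\|u_j\|_s^s .
\end{equation}

Let $G$ be a trigonometric polynomial in $\theta$ with coefficients in $C_c(K)$, and set
\[
g_j=V_j^{-1}\int_K\psi_j(D)\,a_j^+(y',D)\,G(y',\cdot)\,dy' .
\]
Only finitely many $g_j$ are nonzero, and $\sum_jV_j\langle g_j,u_j\rangle=\langle G,U^+u\rangle$. So \eqref{synth} with $s=q$ gives, by duality,
\[
\sum_jV_j\|g_j\|_p^p\lesssim\|G\|_p^p .
\]
Comparing Fourier coefficients with \eqref{T}, we find $T_tG=U^-\big((b_j(D)g_j)_j\big)$. By \eqref{synth} with $s=p$, it follows that $\|T_tG\|_p\lesssim\|G\|_p$. Such $G$ are dense in $L^p$, and convergence in $L^p(\Omega)$ implies convergence in $L^2(\Omega)$. Hence $P$ is bounded on $L^p$.

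\subsection{Unboundedness}
We first record a class of domains of finite width.

\begin{lemma}\label{compact}
If $\overline K=L+\cR$ with $L$ compact and $\cR$ rational, then $W<\infty$.
\end{lemma}

\begin{proof}
Let $\beta\in\Lambda_\Z$ and $y=x+v\in Q_\beta$, with $x\in L$ and $v\in\cR$. By \eqref{gap}, $\one\cdot v\le\kappa\,\beta\cdot v\le\kappa\,\ell_\beta(y)<\kappa$. So all these caps lie in one bounded set.
\end{proof}

Let $n\ge3$, and let $\cR\subset[0,\infty)^n$ be rational. Choose an open circular cone $\Gamma$ with axis $\one$ and half-angle less than $\pi/2$ whose closure contains $[0,\infty)^n$. Put $K=\{y\in\Gamma:|y|<1\}+\cR$, and let $\Omega\subset(\C^*)^n$ be the corresponding domain. It is bounded and pseudoconvex, its recession cone is $\cR$, and $W<\infty$ by Lemma \ref{compact}. The sets $NK$ increase to $\Gamma$.

Fix $w\in\Gamma$, and let
\[
\Phi(y,\theta)=\int_{\R^n}\frac{e^{-\xi\cdot(y+w)+i\xi\cdot\theta}}{I_\infty(2\xi)}\,d\xi,\qquad I_\infty(\xi)=\int_\Gamma e^{-\xi\cdot x}dx,
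\]
where $1/\infty=0$. Up to a constant, this is the Bergman kernel of the tube over $\Gamma$ with one variable fixed. The cone $\Gamma$ is a linear image of the light cone, and it is known that $\Phi\in L^q(\Gamma\times\R^n)$ if and only if $q>\frac{3n-2}{2n}$ (\cite{BB}; see also \cite[\S2.2]{BBGRS}). This condition is $p<\frac{3n-2}{n-2}$. So it suffices to show that $\Phi\in L^q$ whenever $P$ is bounded on $L^q$.

In that case $T_0$ is bounded on $L^q(e^{(q-2)\one\cdot y}dy\,d\theta)$, and this weight is $\sim1$ for $|y|<1$. For a small fixed $\varepsilon>0$ and large $N$, let $G_N$ be the multiple with integral $1$ of the indicator function of the ball of radius $\varepsilon/N$ about $(w/N,0)$ in $K\times\T^n$. Then $\|G_N\|_q\lesssim N^{2n-2n/q}$. By \eqref{T} and the mean value property,
\[
\Phi_N(y,\theta):=N^{-2n}\,T_0G_N\Big(\frac yN,\frac\theta N\Big)=N^{-n}\sum_{\xi\in N^{-1}\Z^n}\frac{e^{-\xi\cdot(y+w)+i\xi\cdot\theta}}{I_N(2\xi)},
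\]
where $I_N(\xi)=\int_{NK}e^{-\xi\cdot x}dx$. By scaling, for each compact $X\subset\Gamma\times\R^n$ and all large $N$, the norm $\|\Phi_N\|_{L^q(X)}$ is bounded by a constant independent of $X$ and $N$.

Fix $y\in\Gamma$. For large $N$, the set $NK$ contains a fixed ball about $(y+w)/2$, so the summands are $O(e^{-\delta|\xi|})$ for some $\delta>0$. Also $I_N(2\xi_N)\to I_\infty(2\xi)$ whenever $\xi_N\to\xi$. This follows from dominated convergence if $\xi$ is in the open dual cone of $\Gamma$, and from Fatou's lemma otherwise. Hence the Riemann sums $\Phi_N$ converge pointwise to $\Phi$, and Fatou's lemma gives $\Phi\in L^q$. The proof of Theorem \ref{bdd} is complete.\qed

\section{Proof of Theorem \ref{main} and its corollary}

\begin{proof}[Proof of Theorem \ref{main}]
By duality we may assume $p>2$. Part (1) is Lemma \ref{test}. In part (2), $\cR$ is rational by Lemma \ref{rational}. If $P$ is bounded on $L^p$, then Lemma \ref{test} and \eqref{gap} give $t<1/\kappa$; when $\cR=\{0\}$ this inequality is automatic. For part (3), apply Theorem \ref{bdd}. If $\kappa\ge3$, then \eqref{range} implies (a). If $\kappa\ge n-1$, it implies (b). Domains of ridge type fall under (c).
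\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A polyhedron is of ridge type, and $\overline K=L+\cR$ with $L$ a polytope. By Lemmas \ref{rational} and \ref{compact}, $W<\infty$ if and only if $\cR$ is rational. Now use Theorem \ref{main}.

(2) A convex Reinhardt domain is complete. So $\cR=[0,\infty)^n$, $\kappa=1$, and each $\beta\in\Lambda_\Z$ has entries $\beta_i\ge1$. Let $y,y'\in Q_\beta$. By convexity of $\Omega$, the point $x$ with $e^{-x_i}=\frac12(e^{-y_i}+e^{-y_i'})$ lies in $K$. Hence
\[
0\le\ell_\beta(x)<1-\sum_i\beta_i\log\cosh\frac{y_i-y_i'}2 .
\]
So the caps $Q_\beta$ have bounded diameters, $W<\infty$, and Theorem \ref{bdd} applies.

(3) Let $\Theta$ be smooth and convex, with $\Theta(s)=0$ for $s\le-1$ and $\Theta(s)=s$ for $s\ge1$. Put $N_k=2^{k^3}$ and
\[
u(z_1)=\sum_{k\ge1}\Big(\frac1{N_k}-\frac1{N_{k+1}}\Big)\Theta(\log|z_1|+k^2),\qquad v(z_2)=\Theta(\log|z_2|+2)-2 .
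\]
On bounded sets, the $k$-th term of $u$ has $C^m$ norm $O(2^{-k^3}e^{(m+1)k^2})$. So $u$ and $v$ are smooth, radial and subharmonic. They are nondecreasing in the radius and tend to $\infty$ with it, and $u(0)=0$. Hence $\Omega=\{u(z_1)+v(z_2)<0\}$ is a bounded pseudoconvex complete Reinhardt domain.

At a boundary point, either $u>0$ or $v=0$. In the first case $u$ has positive radial derivative, by convexity in $\log|z_1|$. In the second, $v=\log|z_2|$ nearby. So the boundary is smooth.

For $(k-1)^2+1\le y_1\le k^2-1$ we have $u=c_k-y_1/N_k$ with a constant $c_k$, and $0\le u<1$ there if $k$ is large. Over this interval $\partial K$ is the segment $y_2=c_k-y_1/N_k$. For $\beta=(1,N_k)$, the function $\ell_\beta$ vanishes on this segment, which therefore lies in $\overline{Q_\beta}$. Thus $\|\one\|_\beta\ge(2k-3)(1-1/N_k)$, and $W=\infty$.

(4) Here $K=\{y_1>0,\ y_2>0,\ e^{-2(y_1+2y_2)}+e^{-2y_3}<1\}$. For $\beta=(1,2,N)$, the function $\ell_\beta$ vanishes on the segment
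\[
y_1+2y_2=\tfrac12\log(N+1),\quad y_1,y_2\ge0,\quad y_3=\tfrac12\log(1+1/N).
\]
So $\|\one\|_\beta\ge\frac14\log(N+1)$, and $W=\infty$.
\end{proof}

\begin{remark}
We check that the domains \eqref{model} have $W<\infty$ and $\kappa=n$. Use the unimodular coordinates $x_i=y_i-y_{k+1}$ for $i\le k$, $x_i=y_i-y_{i+1}$ for $k<i<n$, and $x_n=y_n$. Then $K$ is a product of sets $\{\sum_{i\in B}e^{-2x_i}<1\}$ over blocks $B$ of indices, so it is of ridge type. In the original coordinates, the extreme generators of $\cR$ are $e_i$ for $i\le k$ and $e_1+\dots+e_i$ for $i>k$. Hence $\kappa=n$.

For $\beta\in\Lambda_\Z$ we have $\beta\cdot y=\sum b_ix_i$ with integers $b_i\ge1$. The minimizer $x^0$ is given by $e^{-2x_i^0}=b_i/\sum_{j\in B}b_j$ for $i\in B$. With $s_i=2(x_i-x_i^0)$, the defining inequalities give $\sum b_i(e^{-s_i}-1)\le0$. So
\[
2\ell_\beta=\sum_ib_is_i\ge\sum_i(e^{-s_i}-1+s_i).
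\]
The caps $Q_\beta$ therefore have bounded diameters, and $W<\infty$.
\end{remark}

\section{Concluding remarks}

The $L^p$ range of a bounded pseudoconvex Reinhardt domain is now determined except in one situation: $W<\infty$, the domain is not of ridge type, and either $\kappa=1$, $n\ge3$, or $\kappa=2$, $n\ge4$. There we have shown that the range contains the intervals (a) and (b) of Theorem \ref{bdd}, but we have not found its endpoints. For $\kappa=1$, $n\ge3$, and for $\kappa=2$, $n\ge7$, they cannot depend on $\cR$ alone, as a comparison of Corollary \ref{cor}(1) with Section 5.2 shows. We do not know whether \eqref{range} is always sufficient when $W<\infty$, $\kappa=2$ and $n=4,5,6$.

\begin{thebibliography}{BBGRS}

\bibitem[AFM]{AFM} S. Arya, G. D. da Fonseca and D. M. Mount, \emph{On the combinatorial complexity of approximating polytopes}, Discrete Comput. Geom. 58 (2017).

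\bibitem[BP]{BP} K. Bampouras and K.-M. Perfekt, \emph{Besov spaces and Schatten class Hankel operators for Hardy and Paley--Wiener spaces in higher dimensions}, arXiv:2409.04184; \emph{Boundary-weighted Fourier inequalities for convex domains}, arXiv:2608.19806.

\bibitem[BB]{BB} D. B\'ekoll\'e and A. Bonami, \emph{Estimates for the Bergman and Szeg\H{o} projections in two symmetric domains of $\C^n$}, Colloq. Math. 68 (1995).

\bibitem[BBGR]{BBGR} D. B\'ekoll\'e, A. Bonami, G. Garrig\'os and F. Ricci, \emph{Littlewood--Paley decompositions and Besov spaces related to symmetric cones}, arXiv:math/0305072.

\bibitem[BBGRS]{BBGRS} D. B\'ekoll\'e, A. Bonami, G. Garrig\'os, F. Ricci and B. Sehba, \emph{Analytic Besov spaces and Hardy-type inequalities in tube domains over symmetric cones}, arXiv:0902.2928.

\bibitem[BCEM]{BCEM} C. Bender, D. Chakrabarti, L. D. Edholm and M. Mainkar, \emph{$L^p$-regularity of the Bergman projection on quotient domains}, arXiv:2004.02598.

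\bibitem[CH]{CH} D. Chakrabarti and Z. Huo, \emph{Restricted type estimates on the Bergman projection of some singular domains}, arXiv:2502.21071.

\bibitem[C]{C} L. Chen, \emph{The $L^p$ boundedness of the Bergman projection for a class of bounded Hartogs domains}, arXiv:1304.7898.

\bibitem[D]{D} M. Dostani\'c, \emph{Unboundedness of the Bergman projections on $L^p$ spaces with exponential weights}, Proc. Edinb. Math. Soc. 47 (2004).

\bibitem[EM]{EM} L. D. Edholm and J. D. McNeal, \emph{Bergman subspaces and subkernels: degenerate $L^p$ mapping and zeroes}, J. Geom. Anal. 27 (2017).

\bibitem[FD]{FD} Q. Fu and G. Deng, \emph{$L^p$ boundedness of the Bergman projection on generalizations of the Hartogs triangle in $\C^{n+1}$}, arXiv:2204.08715.

\bibitem[H]{H} Z. Huo, \emph{$L^p$ estimates for the Bergman projection on some Reinhardt domains}, arXiv:1710.02449.

\bibitem[HW]{HW} Z. Huo and B. D. Wick, \emph{Weak-type estimates for the Bergman projection on the polydisc and the Hartogs triangle}, arXiv:1909.05902.

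\bibitem[LW]{LW} Y. Li and Z. Wang, \emph{Strong and weak-type estimates for radial weighted Bergman projections}, arXiv:2607.10742.

\bibitem[R]{R} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem[Z1]{Z1} Y. E. Zeytuncu, \emph{$L^p$ regularity of weighted Bergman projections}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[Z2]{Z2} Y. E. Zeytuncu, \emph{A survey of the $L^p$ regularity of the Bergman projection}, arXiv:2005.08311.

\end{thebibliography}

\end{document}
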